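\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\en}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
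\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title[Hard spheres on flat manifolds]{A first-order phase transition for the hard sphere model on flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bowen, Michelen and Perkins found a phase transition for hard disks in the hyperbolic plane by an argument that depends on non-amenability. We show that equal hard spheres have a first-order phase transition in flat space once some directions are made periodic. This holds on the cylinder $\R^d\times(\R/\Z)$ for every large $d$ and an open set of radii. For every $k\ge2$ it also holds for embedded Euclidean balls in a quotient $\R^n/\Gamma$ with exactly $k$ non-compact directions. The problem in $\R^d$ itself remains open.
\end{abstract}
\maketitle

\section{Introduction}

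Equal balls that interact only by not overlapping form the simplest model of a gas. Simulations going back to Alder and Wainwright \cite{AW} indicate that they freeze in $\R^3$, but no phase transition has been proved in $\R^d$ for any $d$. Bowen, Michelen and Perkins \cite{BMP} recently proved one in the hyperbolic plane, for an unbounded open set of radii. They distinguish two Gibbs measures by showing that factors of a Poisson process cannot approach the optimal packing density. As they point out, this gap closes in Euclidean space. Their result therefore leaves open whether hard spheres can have a phase transition without the help of negative curvature.

We prove that they can. Our spaces are homogeneous, locally Euclidean and of polynomial growth, and the transition is a jump of the density in the thermodynamic sense.

To state the results, let $\bX=\R^k\times T$ with $T$ a flat torus. The \textbf{hard sphere model} of radius $r$ and activity $\lambda$ on a bounded set $U\subset\bX$ is a Poisson process of intensity $\lambda$ on $U$, conditioned to have no two points at distance less than $2r$. Its partition function $Z_U(\lambda)$ is $e^{\lambda\operatorname{Vol}(U)}$ times the probability of this event. A \textbf{Gibbs measure} is a law on packings of $\bX$ whose conditional distribution in each bounded set, given the outside, is the hard sphere model on the part of that set left free. The \textbf{pressure} is the limit of $\log Z_U(\lambda)/\operatorname{Vol}(U)$ along $U=[0,N]^k\times T$. It exists, is convex in $\log\lambda$, and is unchanged by periodic boundary conditions \cite{RuelleBook}.

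\begin{definition}
The model has a \textbf{first-order transition} at $\lambda_c$ if the pressure is not differentiable at $\lambda_c$, and there are two isometry-invariant Gibbs measures of activity $\lambda_c$ with different intensities.
\end{definition}

In the notation of \cite{BMP} this gives $\lambda_u(\bX,r)<\infty$. Our first result is that one periodic direction suffices.

\begin{theorem}\label{T:cylinder}
There are constants $0<c_1<c_2$ and $C$ with the following property. For all sufficiently large $d$ and all $r\in(c_1\sqrt d,c_2\sqrt d)$, the hard sphere model of radius $r$ on $\R^d\times(\R/\Z)$ has a first-order transition. The critical activity and the jump in intensity both lie between $C^{-1}/v_d(2r)$ and $C/v_d(2r)$, where $v_d(2r)$ is the volume of a ball of radius $2r$ in $\R^d$.
\end{theorem}

The balls in Theorem \ref{T:cylinder} wrap around the circle. With more periodic directions this can be avoided.

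\begin{theorem}\label{T:embedded}
For every $k\ge2$ there are $n$ and a lattice $\Gamma\subset\R^n$ of rank $n-k$, all of whose non-zero vectors are longer than $2$, such that the hard sphere model of radius $1$ on $\R^n/\Gamma$ has a first-order transition.
\end{theorem}

Here the particles are ordinary Euclidean unit balls, and a configuration is a $\Gamma$-periodic sphere packing of $\R^n$. The condition $k\ge2$ cannot be dropped, since for $k=1$ the system is one-dimensional and of finite range.

Neither theorem settles the problem in $\R^d$. The dimensions are very large, and the periodic directions are essential to the mechanism, which we describe next.

\subsection{Why a circle?}

In high dimension, two balls that overlap a third rarely overlap each other. One therefore expects the free energy of a density profile to consist of the ideal gas term and the second virial term \cite{FP}. The latter is a quadratic form whose kernel is the indicator of a ball. In $\R^d$ the Fourier transform of this indicator is almost non-negative, and the fluid is very stable. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS} prove uniqueness up to $\lambda v_d(2r)=(e/2+o(1))^{d/2}$.

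On the cylinder, integrating out $\R^d$ leaves approximately the kernel $e^{-\beta\|z\|^2}$ on the circle, where $\|z\|$ is the distance to $\Z$ and $\beta=d/(8r^2)$. This kernel has a corner at the antipode and negative Fourier coefficients of order one. It favors layers already at bounded $\lambda v_d(2r)$. For one value of $\beta$ the second and fourth modes become unstable together, and near this value the layers appear discontinuously.

\subsection{Proof strategy}

An approximation to the pressure cannot by itself produce a corner at a fixed $d$. We need a Peierls estimate whose errors are proportional to the size of an interface and not to the volume it encloses. The usual routes are not available. The two phases are not related by a symmetry, we have no reflection positivity, and the layered profiles form a continuous family.

We compare an interface with a rearrangement of the regions it bounds. Take the region occupied by one phase, and cover space with independent random translates of it, each hiding those below. This is Matheron's dead leaves model \cite{Matheron}. The visible pieces keep at least their share of the free energy, for the same reason that Shearer's inequality holds. Two pieces in the same phase can be joined cheaply by sliding the layers of one into the other. Hence no region can have much more than the equilibrium free energy, whatever its shape, and the energy of the interface is a net loss.

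This argument needs the rest of the configuration to be mostly free of defects. We arrange this by applying it to an extremal counterexample to the Peierls bound. We also need to exclude droplets close to the threshold of being counted as defects. Isoperimetry is too weak for this in high dimension, and we use a version of Struwe's monotonicity formula \cite{Struwe}.

Theorem \ref{T:embedded} follows by using Venkatesh's cyclotomic lattices \cite{Venkatesh} to imitate a short circle with long periods.

\subsection{Related work}

The classical phase transitions in the continuum are those of the Widom--Rowlinson model \cite{RuelleWR} and of the Kac model with four-body repulsion of Lebowitz, Mazel and Presutti \cite{LMP}. The latter is the closest precedent for our method. It also perturbs a mean-field transition, and our use of Jensen's inequality in Lemma \ref{L:coercive} comes from there. Recent examples include a boxed Kac model \cite{HJLP}, saturated interactions \cite{DR} and a specially constructed radial pair potential \cite{OpenAI}. We know of no earlier result for equal round balls in a flat homogeneous space.

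Deducing a first-order transition from a forbidden range of densities goes back to Koteck\'y and Shlosman \cite{KS}; see \cite{BC} for lattice models in high dimension. That resonant modes make a mean-field transition discontinuous is shown in \cite{CP,CGPS}. Other borrowed tools are credited where they appear.

\subsection{Outline of the paper}

\begin{itemize}
\item \S\ref{S:prelim} states a theorem that covers both geometries and collects basic estimates.
\item \S\ref{S:circle} studies the mean-field problem on the circle.
\item \S\ref{S:profiles} attaches a density profile to a packing and compares their free energies.
\item \S\ref{S:energy} shows that a profile of small energy lies in a single phase.
\item \S\ref{S:glue} carries out the rearrangement.
\item \S\ref{S:peierls} deduces the Peierls bound.
\item \S\ref{S:main} proves the main theorems, and \S\ref{S:open} lists open questions.
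\end{itemize}

\section{Preliminaries}\label{S:prelim}

\subsection{A common setting}

Fix $2\le k\le d$ and $\beta\in[1,12]$. Put $\T=\R/\Z$ and
\[
\bY=\R^k\times(\R/d\Z)^{d-k}\times\T,\qquad B_0=\{(x,z)\in\bY:|x|^2+2\beta\|z\|^2<d\}.
\]
We regard functions on $\bY$ as periodic functions of $(x,z)\in\R^d\times\T$. Gradients are taken in $x$. Let $v=v_d(\sqrt d)\le5^d$, and give $\bY$ the Haar measure $dx\,dz/v$.

\begin{definition}
A \textbf{$(d,k,\beta)$-model} consists of a group $\bX=\R^k\times T$ with $T$ a torus, a continuous surjective homomorphism $\varpi:\bX\to\bY$ that is the identity on $\R^k$, and a bounded symmetric open neighborhood $B$ of $0$ in $\bX$, such that
\begin{equation}\label{E:model}
\int_{B\,\triangle\,\varpi^{-1}B_0}(1+|p|)\,dp\le e^{-d}.
\end{equation}
Here $dp$ is the Haar measure that projects to $dx\,dz/v$, and $|p|$ is the length of the $\R^k$-component of $p$. A \textbf{packing} is a set in which no two distinct points differ by an element of $B$.
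\end{definition}

Volumes $|U|$, intensities and the activity, now written $\zeta$, all refer to $dp$.

\begin{theorem}\label{T:general}
There are $\beta_*\in(1,12)$, $\eps_0>0$, $0<\zeta_-<\zeta_+$ and $0<a_-<a_+$ such that the following holds for all large $d$. In every $(d,k,\beta)$-model with $|\beta-\beta_*|\le\eps_0$, there is $\zeta_c\in[\zeta_-,\zeta_+]$ at which the pressure, as a function of $\log\zeta$, has left derivative at most $a_-$ and right derivative at least $a_+$. Both derivatives are intensities of translation-invariant Gibbs measures of activity $\zeta_c$.
\end{theorem}

We work on $\bX_N=\bX/(N\Z)^k$, with $N$ large depending on the model. The hard sphere measure there is $\mu$, and its partition function is $Z$.

Throughout, $d$ is large and $\zeta\in[\zeta_-,\zeta_+]$. The letters $c,C$ denote positive absolute constants, and $\eta$ denotes a quantity at most $e^{-cd}$. All three may change from line to line, so $\eta$ absorbs any fixed power of $d$. Estimates are uniform in $k,\beta,\zeta,N$ and the model. Distances between subsets of $\bX_N$ are measured in the supremum norm of the $\R^k$-coordinate, and $U^+$ is the set of points within distance $\sqrt d$ of $U$. Finally, $g_t$ is the Gaussian density on $\R^d$ with covariance $tI$.

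\subsection{The exclusion kernel}

Let $K$ and $K_0$ denote convolution with the indicators of $B$ and $\varpi^{-1}B_0$. We write $K^j(p,q)$ for the kernel of the $j$th power of $K$. Let $K_1$ be convolution with $\frac12(d-|x|^2-2\beta\|z\|^2)_+$. On functions of $z$ alone, $K_0$ acts as convolution with
\[
J(z)=\bigl(1-2\beta\|z\|^2/d\bigr)^{d/2}.
\]

\begin{lemma}\label{L:kernel}
\begin{enumerate}[(a)]
\item We have $K1\le1$, $K_01\le1$ and $\|(K-K_0)f\|_\infty\le e^{-d}\|f\|_\infty$. Moreover
\[
K^2(p,q)\le e^{-|x_p-x_q|^2/8}+\eta,\qquad K^3(p,q)+K^4(p,q)\le\eta.
\]
\item On $L^2(\R^d\times\T)$ we have $\|K_1-K_0\|=o(1)$ as $d\to\infty$, and the Fourier multiplier of $K_0$ satisfies
\[
|\widehat K_0(\xi,n)-e^{-|\xi|^2/2}\widehat J(n)|\le o(1)\min(|\xi|^2,1),\qquad|\xi|\,|\widehat K_0(\xi,n)|\le C.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first claims follow from $\int J\le\int e^{-\|z\|^2}<1$ and \eqref{E:model}. Two balls of radius at most $\sqrt d$ at distance $s$ intersect inside a ball of radius $(d-s^2/4)_+^{1/2}$, which gives the bound on $K^2$. The points $q$ with $|x_p-x_q|\le\sqrt d/2$ have measure $2^{-d}$, and the bounds on $K^3$ and $K^4$ follow.

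For fixed $z$, the kernels of $K_0$ and $K_1$ are radial in $x$, of mass $J(z)$ and $(1+o(1))J(z)$. Their one-dimensional marginals are proportional to $(d-2\beta\|z\|^2-s^2)_+^{(d\mp1)/2}$. After normalization these are unimodal, bounded, and converge to the standard normal density in $L^1((1+s^2)\,ds)$, uniformly in $z$. This gives (b), using $1-\cos u\le\min(u^2,2)$.
\end{proof}

\subsection{Free energy of a point process}

For a random finite subset $X$ of $V\subset\bX_N$, set
\[
\cP(X)=\zeta|V|-\KL\bigl(X\,\|\,\text{Poisson process of intensity $\zeta$ on $V$}\bigr).
\]
This does not change if $V$ is enlarged. It is concave in the law of $X$ and satisfies the chain rule over disjoint regions. If $X$ is a packing, then
\begin{equation}\label{E:variational}
\cP(X)=\log Z-\KL(X\,\|\,\mu)\le\log Z.
\end{equation}
Let $\psi(a)=a-a\log(a/\zeta)$. This function is concave, at most $\zeta$, and $\frac12$-H\"older on bounded intervals. Suppose that the points of $X$ arrive at times in $[0,1]$, with bounded conditional intensity $\lambda_s(p)$ given the earlier arrivals. The likelihood formula for point processes \cite[Chapter 14]{DVJ} gives
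\begin{equation}\label{E:intensity}
\cP(X)\ge\EE\int_0^1\!\!\int_V\psi(\lambda_s(p))\,dp\,ds,
\end{equation}
with equality when the times are independent and uniform given $X$.

\section{The mean-field problem on the circle}\label{S:circle}

For $\rho\ge0$ on $\T$, define
\[
\Phi(\rho)=\tfrac12\langle\rho,J*\rho\rangle-\int\psi(\rho),\qquad P_*=-\min\Phi,\qquad W=\Phi+P_*.
\]
Truncating $\rho$ at $\zeta$ does not increase $\Phi$. So minimizers exist, and they solve $\rho=\zeta e^{-J*\rho}$. They lie in the convex set
\[
\cD=\{\rho\in L^2(\T):\tfrac12\zeta e^{-2\zeta}\le\rho\le2\zeta\},
\]
on which $W$ is $C$-Lipschitz for the $L^1$ norm. This section proves the two properties of $W$ that we need. Neither requires identifying the minimizers.

\begin{proposition}\label{P:circle}
There are $\beta_*,\eps_0,\zeta_\pm,a_\pm$ and an integer $N_0$ such that the following hold for large $d$, $|\beta-\beta_*|\le\eps_0$ and $\zeta\in[\zeta_-,\zeta_+]$.
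\begin{enumerate}[(a)]
\item Every $\rho\in\cD$ with $W(\rho)\le\eps_0$ is either \textbf{light}, meaning $\int\rho<a_--\eps_0$, or \textbf{heavy}, meaning $\int\rho>a_++\eps_0$. It is light if $\zeta=\zeta_-$ and heavy if $\zeta=\zeta_+$.
\item For $0<\kappa\le\eps_0$, the set $\{\rho\in\cD:W(\rho)\le\kappa\}$ has at most $N_0$ path components. Any two points of a component are joined within it by a path of $L^2$-length at most $N_0$.
\end{enumerate}
\end{proposition}

We begin with the limiting kernel $J_\beta(z)=e^{-\beta\|z\|^2}$.

\begin{lemma}\label{L:resonance}
For some $\beta_*\in(1,12)$ we have $\widehat J_{\beta_*}(2)=\widehat J_{\beta_*}(4)=\min_n\widehat J_{\beta_*}(n)<0$.
\end{lemma}

\begin{proof}
Write the integral over $[-\frac12,\frac12]$ as the integral over $\R$ minus the tails. This gives $\widehat J_\beta(n)=G_n-(-1)^nV_n$, where
\[
G_n=\sqrt{\pi/\beta}\,e^{-\pi^2n^2/\beta},\qquad V_n=e^{-\beta/4}\int_\R e^{-\beta|u|-\beta u^2}\cos(2\pi nu)\,du=2\beta e^{-\beta/4}\,\EE f(2\pi n-\xi).
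\]
Here $f(y)=1/(\beta^2+y^2)$, and $\xi$ is a centered Gaussian of variance $2\beta$ with density $\phi$. A convolution of symmetric unimodal functions is unimodal, so $V_n$ is positive and decreasing in $n\ge0$. In particular the odd coefficients are positive.

Let $\beta\in[1,12]$. Then $2\beta e^{-\beta/4}\ge1$ and $G_4<10^{-5}$. Also
\[
V_4-V_6\ge\int_0^\infty\bigl(\phi(10\pi-y)-\phi(10\pi+y)\bigr)\bigl(f(y-2\pi)-f(y+2\pi)\bigr)\,dy,
\]
and both factors are non-negative. On $[8\pi,12\pi]$ the first has integral at least $1/3$ by Chebyshev's inequality, and the second is at least
\[
\frac{64\pi^2}{(144+100\pi^2)(144+196\pi^2)}>2\cdot10^{-4}.
\]
Thus $V_4-G_4>V_6$. So $\widehat J_\beta(4)<0$, and the minimum is attained at $n=2$ or $n=4$.

For $\beta=1$, Jensen's inequality gives $\EE f(4\pi-\xi)\ge1/(3+16\pi^2)>0.006$. On the other hand $\EE f(8\pi-\xi)\le1/(36\pi^2)+e^{-\pi^2}<0.003$ and $G_2<10^{-5}$. Hence $\widehat J_1(2)<\widehat J_1(4)$. For $\beta=12$ we have $V_2\le e^{-3}/6<0.01<G_2$, so $\widehat J_{12}(2)>0$. The intermediate value theorem finishes the proof.
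\end{proof}

For (b) we use a finiteness theorem of real analytic geometry \cite{Hardt,Teissier}.

\begin{fact}\label{F:subanalytic}
Let $S\subset\R^i\times\R^j$ be compact and subanalytic. There is a constant that bounds, for every fiber $S_y\subset\R^j$, the number of its components and the diameter of each component in its intrinsic length metric.
\end{fact}

\begin{proof}[Proof of Proposition \ref{P:circle}]
(a) First replace $J$ by $J_{\beta_*}$. Let $\bar\rho(\zeta)$ be the constant solution of $\rho=\zeta e^{-J*\rho}$, and let $\zeta_*$ be the infimum of those $\zeta$ for which it is not a minimizer. Convexity gives $\zeta_*\ge1$. If $\bar\rho=-1/\widehat J(2)$ and $u=\cos4\pi z+\cos8\pi z$, then
\[
\Phi(\bar\rho(1+su))-\Phi(\bar\rho)=-\bar\rho s^3/8+O(s^4).
\]
Hence $\bar\rho(\zeta_*)<-1/\widehat J(2)$, and $1+\bar\rho(\zeta_*)\widehat J(n)>0$ for all $n$. By the implicit function theorem, for $\zeta$ near $\zeta_*$ the constant is the only solution in a fixed neighborhood in $C(\T)$. Solutions are precompact in $C(\T)$. It follows that the non-constant minimizers at $\zeta_*$ form a non-empty compact set.

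The mass $\int\rho$ of a minimizer is non-decreasing in $\zeta$, so these minimizers have mass at least $\bar\rho(\zeta_*)$. Every solution satisfies $-\Phi(\rho)=\int\rho+\frac12\langle\rho,J*\rho\rangle$. A minimizer of mass $\bar\rho(\zeta_*)$ therefore has the same quadratic term as the constant, and hence the same value of $\int\psi$. By strict concavity it is constant.

We can thus choose $a_-<a_+$ strictly between $\bar\rho(\zeta_*)$ and the least mass of a non-constant minimizer. Take $\zeta_-<\zeta_*<\zeta_+$ close together. By compactness and monotonicity, no minimizer for $\zeta\in[\zeta_-,\zeta_+]$ has mass in $[a_-,a_+]$. Those for $\zeta_-$ have smaller mass, and those for $\zeta_+$ have larger mass. If $d\to\infty$, $\beta\to\beta_*$ and $W(\rho)\to0$, then every weak limit of $\rho$ is a minimizer for $J_{\beta_*}$. This gives (a) for small $\eps_0$.

(b) Let $\Pi$ project onto the frequencies $|n|\le n_0$, where $n_0$ is such that $|\widehat J(n)|\le1/(4\zeta)$ for $|n|>n_0$ and all parameter values. For $\xi$ in the range of $\Pi$, the functional
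\[
\Phi_\xi(\rho)=W(\rho)+\tfrac12\|\Pi\rho-\xi\|^2
\]
has Hessian at least $1/(4\zeta)$ on $\cD$. Let $\rho_\xi$ be its minimizer on $\cD$ and $\Psi(\xi)$ its minimum.

Decrease $\eps_0$ so that $\Psi(\xi)<2\eps_0$ implies $\|\Pi\rho_\xi-\xi\|_\infty<\log2$. Then the constraints defining $\cD$ are inactive, and $\rho_\xi=\zeta\exp(-J*\rho_\xi-\Pi\rho_\xi+\xi)$. The kernel $J\in C(\T)$ is analytic in $(\beta,1/d)$ near $1/d=0$. By the implicit function theorem, $\rho_\xi$ and $\Psi-P_*$ are analytic in $(\xi,\zeta,\beta,1/d)$ where $\Psi<2\eps_0$. Since $-P_*$ is the minimum of $\Psi-P_*$ over $\xi$, the sets $\{\Psi\le\kappa\}$ are the fibers of a compact subanalytic set. So Fact \ref{F:subanalytic} applies to them.

Now $\rho\mapsto\Pi\rho$ maps $\{W\le\kappa\}$ into $\{\Psi\le\kappa\}$, and the uniformly Lipschitz map $\xi\mapsto\rho_\xi$ maps back. If $W(\rho)\le\kappa$, the segment from $\rho$ to $\rho_{\Pi\rho}$ stays in $\{W\le\kappa\}$ by convexity of $\Phi_{\Pi\rho}$. This transfers both bounds.
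\end{proof}

\section{From packings to profiles}\label{S:profiles}

This section compares the free energy of a random packing with that of a density profile. The errors are local, which will let us make the comparison only near an interface. For a packing $X$, define
\[
w(p)=\zeta\one\{X\cap(p+B)=\emptyset\},\qquad\rho=\zeta e^{-K_0w},\qquad R=\log(\rho/\zeta)+K_0\rho=K_0(\rho-w).
\]
We call $\rho$ the \textbf{profile} of $X$. It is a function of $(x,z)$, and $\rho_x=\rho(x,\cdot)$ belongs to $\cD$. Both $|\nabla\rho|$ and $|\nabla R|$ are at most $d^C$.

\begin{definition}
A random packing is \textbf{tame} if its law has a positive density with respect to $\mu$ whose logarithm changes by at most $e^{-d}$ when a point is added.
\end{definition}

Let $X$ be tame, and give its points independent uniform times in $[0,1]$. The GNZ equation reads
\begin{equation}\label{E:GNZ}
\EE\sum_{(q,s)\in X}f(q,s,X-(q,s))=\EE\iint f(q,s,X)\,w'(q)\,dq\,ds,\qquad w'=w\,(1+O(e^{-d})).
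\end{equation}

\subsection{Poisson approximation}

For $S\subset\bX_N\times[0,1]$, let $n_S(p)$ count the points of $X\cap S$ located in $p+B$. Put
\[
m_S(p)=\int_SK(p,q)w(q)\,dq\,ds,\qquad\Delta_S(p)=\one\{n_S(p)=0\}-e^{-m_S(p)}.
\]
The next lemma is a form of the Stein--Chen method \cite{Chen}.

\begin{lemma}\label{L:poisson}
For every bounded function $F$ of the timed configuration,
\[
|\EE[F\Delta_S(p)]|\le C\sup_X\int_SK(p,q)\,|F(X+(q,s))-F(X)|\,dq\,ds+\eta\|F\|_\infty.
\]
\end{lemma}

\begin{proof}
Write $n=n_S(p)$, $m=m_S(p)$ and $\phi(u)=\EE[Fu^ne^{-um}]$. We must bound $\phi(0)-\phi(1)$. By \eqref{E:GNZ},
\[
\phi'(u)=\EE\int_SK(p,q)\,u^n\bigl(w'(q)F^+e^{-um^+}-w(q)Fe^{-um}\bigr)\,dq\,ds,
\]
where $+$ means evaluation at $X+(q,s)$. Adding $q$ changes $w$ only on $q+B$, so $|m^+-m|\le\zeta K^2(p,q)$. Now use $K^3\le\eta$.
\end{proof}

Call $F$ \textbf{insensitive} if $|F|\le C$ and the supremum in Lemma \ref{L:poisson} is at most $\eta$ for all $p$ and $S$. By the last step of the proof, every $m_{S'}(p')$ and $\rho(p')$ is insensitive. So are averages and Lipschitz functions of these.

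\begin{corollary}\label{C:weak}
If $F(q)$ is insensitive for each $q$, then $\EE|K(F\Delta_S)(p)|^2\le\eta$. For every set $V$ and almost every $p$,
\begin{equation}\label{E:residual}
\EE|K((w-\rho)\one_V)(p)|\le\eta,\qquad\EE\bigl[|R(p)|+|\nabla R(p)|\bigr]\le\eta.
\end{equation}
\end{corollary}

\begin{proof}
Lemma \ref{L:poisson} gives
\[
|\EE[F(q)\Delta_S(q)F(q')\Delta_S(q')]|\le CK^2(q,q')+\eta.
\]
Integrate against $K(p,q)K(p,q')$ and use $K^4\le\eta$. When $S$ is the whole space, $\zeta\Delta_S=w-\rho+O(\eta)$. This proves everything except the gradient bound.

The operator $\partial_jK_0$ is convolution with a signed measure dominated by $\sqrt d$ times a probability measure. Under the latter, $x$ is uniform on a sphere of squared radius in $[d-6,d]$, given $z$. Two independent samples satisfy $|x-x'|^2\ge d/2$ with probability $1-\eta$. So $K^2$ has average at most $\eta$, and the same argument applies.
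\end{proof}

\subsection{The local free energy}

For $V\subset\bX_N$, define
\[
\lambda^V_s(p)=\EE\bigl[w'(p)\mid X\cap(V\times[0,s))\bigr],\qquad\pi_V(p)=\EE\int_0^1\psi(\lambda_s^V(p))\,ds,\qquad\pi=\pi_{\bX_N}.
\]
By \eqref{E:GNZ}, $\lambda^V_s$ is the conditional intensity of $X\cap V$. Hence $\cP(X\cap V)=\int_V\pi_V$.

\begin{lemma}\label{L:entropy}
For a tame packing and all sets $U,V$:
\begin{enumerate}[(a)]
\item $\pi\le\pi_V\le\zeta$;
\item $\pi_V(p)\ge\EE\bigl[\psi(\rho)-\frac12\rho K_0(\rho\one_V)\bigr](p)-\eta$;
\item $\int_U\pi\le\EE\int_U\bigl(\psi(\rho)-\frac12\rho K_0\rho\bigr)+\eta|U^+|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Jensen's inequality. For (b), let $S=V\times[0,s)$ and
\[
A=\zeta\one\{n_S(p)=0\}e^{-m_{S^c}(p)}.
\]
Apply Lemma \ref{L:poisson} to $S^c$, with $F$ any bounded function of $X\cap S$. This shows that $\lambda_s^V(p)$ is within $\eta$ of $\EE[A\mid X\cap S]$ in $L^1$. By Jensen's inequality, $\EE\psi(\lambda_s^V(p))\ge\EE\psi(A)-\eta$. Since $\psi(A)=A(1+m_{S^c}(p))$, Lemma \ref{L:poisson} applied to $S$ gives
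\[
\EE\psi(A)=\EE\bigl[\zeta e^{-Kw}(1+Kw-sK(w\one_V))\bigr](p)+O(\eta)=\EE\bigl[\psi(\rho)-s\rho K_0(\rho\one_V)\bigr](p)+O(\eta),
\]
where the last step uses \eqref{E:residual}. Integrate over $s$.

For (c), take $V=\bX_N$, and let $\cF_s$ be generated by the points arriving before time $s$. The loss in Jensen's inequality is at most $C(\EE\Var(K_0w(p)\mid\cF_s))^{1/4}+\eta$. By H\"older's inequality it suffices to show that
\begin{equation}\label{E:pinning}
\int_U\int_0^1\EE\Var(K_0w(p)\mid\cF_s)\,ds\,dp\le\eta|U^+|.
\end{equation}
We argue as in the pinning lemma \cite{Montanari}. Fix $q$, write $G=w(q)$ and $\lambda_s=\lambda_s^V$, and set
\[
f_s(q')=\EE[w'(q')G(X+q')\mid\cF_s]-\lambda_s(q')\EE[G\mid\cF_s],\qquad I=\sum_{(q',s)\in X}f_s(q')-\iint f_s\lambda_s.
\]
By \eqref{E:GNZ}, $\EE[GI]=\EE\iint f_s^2$. The martingale isometry gives $\EE I^2\le2\zeta\,\EE\iint f_s^2$. Hence $\EE\iint f_s^2\le2\zeta^3$. Moreover
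\[
\Cov(w(q),w(q')\mid\cF_s)=f_s(q')+O(K(q,q')+e^{-d}).
\]
The left side of \eqref{E:pinning} is at most the integral over $q\in U^+$ of
\[
\iint K_0^2(q,q')\,\EE|\Cov(w(q),w(q')\mid\cF_s)|\,dq'\,ds\le CK_0^4(q,q)^{1/2}+\eta\le\eta.\qedhere
\]
\end{proof}

\subsection{Realizing a profile}

In the other direction, we fill a region with a prescribed profile by adding particles one at a time.

\begin{lemma}\label{L:fill}
Let $\cC\subset\bX_N$ be a fixed set. Let $X'$ be a random packing disjoint from $\cC$, and let $f:\cC\to[c,C]$ and $\phi:\cC\to[0,C]$ be random functions on the same probability space. Extend $f$ by zero, and put
\[
\Xi_0(p)=\one\{X'\cap(p+B)=\emptyset\}\,e^{\phi(p)}.
\]
Suppose that $\EE|K(f(1-\Xi_0))(p)|^2\le\eta$ for all $p$. Then adding points in $\cC$ gives a random packing $X''$ with
\[
\cP(X'')\ge\cP(X')+\EE\int_\cC\Xi_0\bigl(\psi(f)-f\phi-\tfrac12fKf\bigr)-\eta|\cC|.
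\]
\end{lemma}

\begin{proof}
Given $(X',f,\phi)$, let points arrive during $[0,1]$ with conditional intensity $f\Xi_s$. Here $\Xi_s(p)=\Xi_0(p)e^{sKf(p)}$ until a point arrives in $p+B$, and $\Xi_s(p)=0$ afterwards. The result is a packing. With $\Theta_s=K(f(1-\Xi_s))$ we have
\[
d\Xi_s=\Xi_s\Theta_s\,ds+d\mathcal N_s,
\]
where the martingales $\mathcal N(p)$ and $\mathcal N(q)$ have predictable covariation at most $CK^2(p,q)$. So $\EE|K(f\mathcal N_s)(p)|^2\le CK^4(p,p)\le\eta$. Gronwall's inequality now gives $\sup_{p,s}\EE\,\Theta_s(p)^2\le\eta$.

Consequently $\EE[F(\Xi_s(p)-\Xi_0(p))]=O(\eta)$ for every bounded $F$ known at time $0$. Since $\psi(f\Xi_s)=\Xi_s(\psi(f)-f\phi-sfKf)$, the lemma follows from \eqref{E:intensity}, concavity and the chain rule.
\end{proof}

Taking $\cC=\bX_N$, $X'=\emptyset$, $\phi=0$ and $f$ a minimizer of $\Phi$, we get
\begin{equation}\label{E:pressure}
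\mathsf p:=\frac{\log Z}{|\bX_N|}\ge P_*-\eta.
\end{equation}

\section{Profiles of small energy}\label{S:energy}

We show here that small energy in a large Gaussian window forces the profile into one phase near the center of the window. For a profile $\rho$, define
\begin{gather*}
\en(x)=P_*+\int_\T\bigl(\tfrac12\rho K_0\rho-\psi(\rho)\bigr)\,dz,\qquad\en^+(x)=W(\rho_x)+\int_\T|\nabla\rho|^2\,dz,\\
H_t=g_t*\en,\qquad\cE_t=g_t*\en^+,\qquad\delta_t=g_t*\int_\T(|R|+|\nabla R|)\,dz.
\end{gather*}
For a tame packing, \eqref{E:residual} gives $\EE\delta_t(x)\le\eta$.

\subsection{Coercivity and monotonicity}

The next two lemmas are deterministic. In their proofs we work at $x=0$, write $h=g_t$ and $G=\int h|\nabla\rho|^2$, and take integrals and inner products with respect to $dx\,dz$ on $\R^d\times\T$.

\begin{lemma}\label{L:coercive}
For $t\ge d^2$,
\[
c\,\cE_t-d^C(t^{-1}+\delta_t)\le H_t\le C\cE_t+d^Ct^{-1}.
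\]
\end{lemma}

\begin{proof}
Put $f=\sqrt h\,\rho$ and $u=g_{1/2}*\rho$. Let $\mathcal Q$ be the quadratic form with multiplier $\min(|\xi|^2,1)$, evaluated at $f$. Write $\approx$ for equality up to $O(d^C/t)$.

Since $\|\sqrt{h(\cdot+y)}-\sqrt h\|_2^2\le|y|^2/(4t)$, symmetrizing gives $\langle h\rho,K_0\rho\rangle\approx\langle f,K_0f\rangle$. With $m=(x+y)/2$ we also have
\[
\int h(s)g_{1/2}(s-x)g_{1/2}(s-y)\,ds=g_1(x-y)g_{t+1/4}(m),\qquad\sqrt{h(x)h(y)}=h(m)e^{-|x-y|^2/(8t)}.
\]
Together with $\|g_{t+s}-g_t\|_1\le ds/t$, these give $\int hu^2\approx\langle f,g_1*f\rangle$ and $\int hu\,(J*u)\approx\langle f,g_1*J*f\rangle$.

As $\psi''\le-1/\zeta$ on the range of $\rho$,
\[
g_{1/2}*\psi(\rho)\le\psi(u)-\tfrac1{2\zeta}\bigl(g_{1/2}*\rho^2-u^2\bigr).
\]
Integrate against $h$ and use $W(u_x)\ge0$. By Lemma \ref{L:kernel}(b),
\[
H_t\ge\tfrac1{2\zeta}\langle f,f-g_1*f\rangle+\tfrac12\langle f,K_0f-g_1*J*f\rangle-d^C/t\ge c\mathcal Q-d^C/t.
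\]
The same lemma gives
\[
H_t-\int hW(\rho_x)\approx\tfrac12\langle f,K_0f-J*f\rangle=O(\mathcal Q).
\]

It remains to compare $\mathcal Q$ with $G$. In one direction, $\mathcal Q\le\|\nabla f\|^2\le2G+Cd/t$. In the other, we have $\nabla\rho=\rho(\nabla R-\nabla K_0\rho)$, $\|\sqrt h\,\nabla K_0\rho-\nabla K_0f\|^2\le d^C/t$ and $\|\nabla K_0f\|^2\le C\mathcal Q$. Hence $G\le C\mathcal Q+d^C(t^{-1}+\delta_t)$.
\end{proof}

In the next lemma it is essential that the exponent does not depend on $d$.

\begin{lemma}\label{L:monotone}
There is an absolute integer $C_*$ such that, for $d^2\le t\le t'$,
\[
\cE_t\le C(t'/t)^{C_*}\Bigl(\cE_{t'}+d^Ct^{-1}+d^C\delta_t+d^C\int_t^{t'}\delta_s\,ds\Bigr).
\]
\end{lemma}

\begin{proof}
We have $2\,\partial_tH_t=\int\en\,\Delta h$ and $R=K_0\rho-\psi'(\rho)$. Integration by parts and the symmetry of $K_0$ give
\[
4\,\partial_tH_t+2\int R\,\nabla h\cdot\nabla\rho=\int\nabla\rho\cdot\bigl(\nabla h\,K_0\rho-K_0(\rho\nabla h)\bigr).
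\]
On the right, replace $\nabla h(x)-\nabla h(y)$ by $\nabla^2h(x)(x-y)$. Since $|x-y|\le\sqrt d$, Taylor's formula and Cauchy--Schwarz bound the error by $d^Ct^{-3/2}\sqrt G$. The kernel of $K_1$ has gradient $-x$ times that of $K_0$, so the main term is
\[
-\sum_{i,j}\int\partial_{ij}h\;\partial_i\rho\;K_1\partial_j\rho,\qquad\text{where}\quad\partial_{ij}h=h\Bigl(\frac{x_ix_j}{t^2}-\frac{\one\{i=j\}}t\Bigr).
\]
Set $\phi=\sqrt h\,x\cdot\nabla\rho/t$ and $\phi_j=\sqrt{h/t}\,\partial_j\rho$. The weights $\sqrt h\,x_j/t$ and $\sqrt{h/t}$ have gradients of $L^2$ norm at most $d^C/t$. Moving them through $K_0$ or $K_1$ therefore costs $d^C/t$ in $L^2$. Thus
\[
4\,\partial_tH_t\ge-\langle\phi,K_1\phi\rangle+\sum_j\langle\phi_j,K_1\phi_j\rangle-d^Ct^{-1}\bigl(\|\phi\|+\sqrt{G/t}\bigr)-C\|\phi\|\sqrt{\delta_t}.
\]
The sum is at least $-2G/t$. For the first term, $-K_0\nabla\rho=\nabla\rho/\rho-\nabla R$ gives
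\[
\|K_0\phi+\phi/\rho\|^2\le d^Ct^{-2}+2\int h\,\frac{|x|^2}{t^2}\,|\nabla R|^2\le d^C(t^{-2}+\delta_t),
\]
where we split the integral at $|x|=t$. Since $\rho\le\zeta$ and $\|K_1-K_0\|=o(1)$, the first term supplies $\|\phi\|^2/(2\zeta)$. This absorbs the terms linear in $\|\phi\|$. With Lemma \ref{L:coercive} we obtain
\[
\partial_tH_t\ge-CG/t-d^C(t^{-2}+\delta_t)\ge-C_*H_t/t-d^C(t^{-2}+\delta_t).
\]
Integrate $\partial_t(t^{C_*}H_t)$ and apply Lemma \ref{L:coercive} at both ends.
\end{proof}

\subsection{Phases and blocks}

Let $\gamma=8C_*+3$, and fix an integer $M\ge3(\gamma+2)$. No exponent in a factor $d^C$ below depends on $M$, and we take $M$ larger than all of them. Set
\[
Q_j=d^{M^j}\quad(1\le j\le N_0+1),\qquad L=Q_{N_0+1}^4,\qquad\cM=\{\rho\in\cD:W(\rho)\le L^{-1/4}\}.
\]
The path components of $\{W\le1/Q_j\}$ partition $\cM$. These partitions get finer as $j$ grows and have at most $N_0$ classes. So those for $j$ and $j+1$ agree for some $j\le N_0$. Put $Q=Q_j$, and call the components $\cU_1,\cU_2,\dots$ of $\{W\le1/Q\}$ the \textbf{phases}. By Proposition \ref{P:circle}, each phase is entirely light or entirely heavy, and
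\begin{equation}\label{E:paths}
\text{any two points of $\cU_\sigma\cap\cM$ are joined in $\{W\le Q^{-M}\}$ by a path of length at most $N_0$.}
\end{equation}
Note that $d^M\le Q\le L^{1/(4M)}$, and that $L$ does not depend on $\zeta$. Our remaining parameters are
\[
\ell=L/d,\qquad t_0=L^2/Q^8,\qquad t_1=\ell^2,\qquad t_2=L^2,\qquad\theta=Q^{-\gamma}/L.
\]

Take $N$ to be a multiple of $\ell$. Cut $\bX_N$ into \textbf{blocks}, each the product of $T$ and a cube of the grid $\ell\Z^k$. Every block has measure $\mathsf b=\ell^kd^{d-k}/v\ge(d/5)^d$. A block $b$ is represented in $\R^d$ by a box of diameter at most $L/\sqrt d$, whose center we call $x_b$.

For $L^2/2\le t\le L^2$, the density $g_t$ has mass $1-\eta$ on $\{|x|\le2L\sqrt d\}$. On that set it changes by a bounded factor under shifts of length at most $4L/\sqrt d$. So for $f\ge0$,
\begin{equation}\label{E:harnack}
g_t*f(x+y)\le C\,g_t*f(x)+\eta\|f\|_\infty\qquad\text{if }|y|\le4L/\sqrt d.
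\end{equation}
Bounding a Riemann sum by $1+2/d$ in each coordinate also gives
\begin{equation}\label{E:sum}
\sum_bg_t*f(x_b)\le\frac C{\mathsf b}\int_{\bX_N}f\,dp.
\end{equation}

The function $F_\sigma=\min(1,2-2QW)\one_{\cU_\sigma}$ is $CQ$-Lipschitz on $\cD$, and it is locally constant where $W<1/(2Q)$. Therefore
\begin{equation}\label{E:gradF}
|\nabla F_\sigma(\rho_x)|\le CQ^2\en^+(x).
\end{equation}
Let $\chi_{\sigma,t}=g_t*F_\sigma(\rho)$. Both $F_\sigma(1-F_\sigma)$ and $1-\sum_\sigma F_\sigma$ are at most $2QW$. Under $g_t$, the Gaussian Poincar\'e inequality \cite{Pisier} states that $\EE|f-\EE f|\le2\sqrt t\,\EE|\nabla f|$. Hence, for $t\ge1$,
\begin{equation}\label{E:pure}
\chi_{\sigma,t}(1-\chi_{\sigma,t})+\Bigl(1-\sum_{\sigma'}\chi_{\sigma',t}\Bigr)\le CQ^2\sqrt t\,\cE_t.
\end{equation}

\begin{definition}
A block $b$ is \textbf{in phase $\sigma$} if $\cE_{t_2}(x_b)\le3\theta$ and $\chi_{\sigma,t_2}(x_b)\ge1/4$. It is \textbf{typically in phase $\sigma$} if this has probability at least $1-e^{-d}$.
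\end{definition}

By \eqref{E:pure}, a block with $\cE_{t_2}(x_b)\le3\theta$ is in exactly one phase $\sigma$. Since $\|g_{t_2}(\cdot+y)-g_{t_2}\|_1\le|y|/L$, it then satisfies
\begin{equation}\label{E:near}
\chi_{\sigma,t_2}(x)\ge1-o(1)\qquad\text{for }|x-x_b|\le4L/\sqrt d.
\end{equation}
In particular, two blocks that touch cannot be in different phases.

Inequality \eqref{E:pure} bounds the proportion of the wrong phase only by $CQ^{2-\gamma}$. We need a bound much smaller than $\theta\ell=Q^{-\gamma}/d$, and monotonicity provides it.

\begin{lemma}\label{L:clear}
Let $X$ be tame and let $b$ be typically in phase $\sigma$. Let $|y-x_b|\le L/\sqrt d$, and let $Y$ be independent of $X$ with density $g_{t_1}$. Then
\[
\EE\,\en^+(y+Y)\le d^C\theta,\qquad\PP(\rho_{y+Y}\notin\cU_\sigma\cap\cM)\le d^CQ^{-\gamma-2}.
\]
\end{lemma}

\begin{proof}
Let $|x-x_b|\le4L/\sqrt d$ and $t\in[t_0,t_2]$. By \eqref{E:harnack} and Lemma \ref{L:monotone},
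\begin{equation}\label{E:allscales}
\cE_t(x)\le C(t_2/t)^{C_*}\theta+\text{(a non-negative term of mean at most $\eta$)}.
\end{equation}
Taking $t=t_1$ proves the first claim.

Next, $\partial_t\chi_{\sigma,t}=\frac12\nabla g_t*\nabla F_\sigma(\rho)$. So \eqref{E:gradF} gives $|\partial_t\chi_{\sigma,t}|\le CQ^2\sqrt{d/t}\,\cE_t+\eta$. Integrating and using \eqref{E:allscales}, we bound $|\chi_{\sigma,t_0}(x)-\chi_{\sigma,t_2}(x)|$ by
\[
C\sqrt d\,Q^{2+8C_*-\gamma}=C\sqrt d/Q
\]
plus a term of mean at most $\eta$. By \eqref{E:near}, $\chi_{\sigma,t_0}(x)\ge1/2$ with probability $1-\eta$. Now \eqref{E:pure} yields
\[
\EE[1-\chi_{\sigma,t_0}(x)]\le CQ^2\sqrt{t_0}\,\EE\cE_{t_0}(x)+\eta.
\]
Average over $x$ with density $g_{t_1-t_0}(x-y)$, which has mass $1-\eta$ in the allowed ball. We get
\[
\EE[1-F_\sigma(\rho_{y+Y})]\le CQ^2\sqrt{t_0}\,d^C\theta+\eta\le d^CQ^{-\gamma-2}.
\]
Finally, $\PP(\rho_{y+Y}\notin\cM)\le d^C\theta L^{1/4}\le Q^{-\gamma-2}$ by Markov's inequality.
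\end{proof}

\section{Interfaces lose free energy}\label{S:glue}

We identify a set of blocks with its union, so that $|D|=\mathsf b\,\#D$. This section is devoted to the following estimate.

\begin{proposition}\label{P:cost}
Let $X$ be tame and let $D$ be a set of blocks. Suppose that $\EE\cE_{t_2}(x_b)\ge\theta/3$ for every $b\in D$, and that every other block is typically in some phase. Then $\KL(X\,\|\,\mu)\ge\theta|D|/d^2$.
\end{proposition}

Lift the translations in $x$ to an action of $\R^d$ on $\bX$ by translations, and put $\bar\pi=g_{t_1}*\pi$. A face between two adjacent blocks has \textbf{area} $\mathsf b/\ell$. For a set of blocks $A$, let $|\partial A|$ be the total area of its boundary faces.

\begin{lemma}\label{L:leaves}
If $X$ is tame and all blocks of $A$ are typically in the same phase $\sigma$, then
\[
\int_A\bar\pi\le\mathsf p|A|+Q^{-\gamma-1}|\partial A|.
\]
\end{lemma}

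\begin{proof}
We may assume that $A\ne\emptyset$. We build a packing of all of $\bX_N$ from copies of $X$ and apply \eqref{E:variational}.

\smallskip\emph{Step 1: the covering.} For $i\ge1$ take independently a copy $X^{(i)}$ of $X$, a uniform translation $u_i$ of the block grid, and a vector $Y_i$ with density $g_{t_1}$. Set $A_i=A+u_i$ and $X_i=X^{(i)}+u_i-Y_i$. Given the shifts, $X_i$ is tame, and we denote its associated functions by $\rho_i,\en_i,\pi_i$. Let $\iota(p)$ be the least $i$ with $p\in A_i$. Call a face \textbf{cut} if $\iota$ differs on its two sides, and let $\Sigma$ be the total area of the cut faces.

For a fixed block $b$, the block $b-u_{\iota(b)}$ is uniform in $A$. A face is cut exactly when the first $A_i$ containing one of its two blocks does not contain both. Hence
\begin{equation}\label{E:share}
\EE\int\pi_{\iota(p)}(p)\,dp=\frac{|\bX_N|}{|A|}\int_A\bar\pi,\qquad\EE\Sigma\le\frac{|\bX_N|}{|A|}|\partial A|.
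\end{equation}

\smallskip\emph{Step 2: joining the profiles.} Let $\ell_1=Q^{\gamma+2}$ and $\ell_2=\ell_1^3$, so that $\ell_2$ divides $\ell$. Divide each cut face into \textbf{patches}, each the product of $T$ and a $(k-1)$-dimensional cube of side $\ell_2$. Consider a patch with center $y$ that separates the indices $i$ and $j$. Call it \textbf{regular} if $(\rho_i)_y$ and $(\rho_j)_y$ both lie in $\cU_\sigma\cap\cM$. Its \textbf{box} is the set of points at normal distance at most $\ell_1$ that project into the patch, farther than $\ell_1$ from its boundary. Different boxes are disjoint.

In the box of a regular patch, let $\tilde\rho$ depend only on $z$ and the normal coordinate. Let it run at constant speed from $(\rho_i)_y$ to $(\rho_j)_y$ along a path from \eqref{E:paths}, chosen measurably. Elsewhere let $\tilde\rho=\rho_\iota$. Define $\tilde\en$ from $\tilde\rho$ by the formula for $\en$. We claim that
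\begin{equation}\label{E:join}
\EE\int(\tilde\en-\en_\iota)\,dp\le d^C\ell_1^{-1}\,\EE\Sigma.
\end{equation}

Condition on the $u_i$, but not on the $Y_i$, so that Lemma \ref{L:clear} applies on both sides of each patch. The integrand is bounded. It vanishes farther than $\sqrt d$ from the cut faces and the regular boxes. Let the \textbf{interior} of a patch be the set of points at normal distance at most $\ell_1+\sqrt d$ that project into the patch, at least $2\ell_1$ from its boundary. A contributing point outside the regular interiors lies within $\sqrt d$ of an irregular patch or within $2\ell_1$ of the boundary of a patch. By Lemma \ref{L:clear}, such points have expected measure at most
\[
d^C\bigl(Q^{-\gamma-2}+\ell_1^2/\ell_2\bigr)\Sigma\le d^C\ell_1^{-1}\Sigma.
\]

In a regular interior, replace $\rho_i$ and $\rho_j$ by their values at $y$ when computing $\tilde\en$ and $\en_\iota$. Lemma \ref{L:clear} gives $\EE\|(\rho_i)_x-(\rho_i)_y\|\le|x-y|(d^C\theta)^{1/2}$. So the expected error per unit area is at most $d^C\ell_1\ell_2L^{-1/2}\le\ell_1^{-1}$. After the replacement, $\en_\iota$ is a value of $W$ and hence non-negative. Also $\tilde\rho$ becomes a function $\rho^*$ of $z$ and the normal coordinate $s$. Its energy per unit area is
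\[
\int_{|s|\le\ell_1+\sqrt d}W(\rho^*_s)\,ds+\frac12\int_\R\langle\rho_s^*,(K_0\rho^*)_s-J*\rho^*_s\rangle\,ds.
\]
The first term is at most $4\ell_1Q^{-M}$. After symmetrizing, the second is bounded by an average of $\int\|\rho^*_{s+s'}-\rho^*_s\|^2\,ds$ over $|s'|\le\sqrt d$. This is at most $Cd/\ell_1$, and \eqref{E:join} follows.

\smallskip\emph{Step 3: keeping the particles away from the cuts.} Now condition on all the $u_i$ and $Y_i$. Let $\cC$ be the set of points within $2\ell_1$ of a cut face, and put
\[
V_i=\{\iota=i\}\setminus\cC,\qquad U_i=\{\iota=i\}\cap\cC^+.
\]
Different sets $V_i$ are at least $4\ell_1$ apart, and $\tilde\rho=\rho_i$ within $3\sqrt d$ of $V_i$. Summing over the cut faces and the blocks near each, and using $(1+C\ell_1/\ell)^k\le2$, gives $\sum_i|U_i^+|\le C\ell_1\Sigma$.

For $i=1,2,\dots$ in turn, let $V_i'$ be the part of $V_i$ not excluded by the points kept so far, and keep $X_i\cap V_i'$. The result is a packing $X'$. Points in different sets $V_i$ can exclude each other only through $B\setminus\varpi^{-1}B_0$. So a given point of $V_i$ lies outside $V_i'$ with probability at most $\eta$. Moreover, the set of $p$ with $\iota(p)\ne\iota(p+q)$ has measure at most $\sqrt d\,|q|\,\Sigma$. Thus \eqref{E:model} gives $\sum_i\EE|V_i\setminus V_i'|\le\eta\Sigma$.

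The set $V_i'$ is independent of $X_i$. Use the chain rule, with Lemma \ref{L:entropy}(a) outside $\cC^+$ and Lemma \ref{L:entropy}(b) inside. Writing $\phi=K_0(\tilde\rho\one_{\cC^c})$, we obtain
\begin{equation}\label{E:kept}
\cP(X')\ge\int_{(\cC^+)^c}\pi_\iota+\EE\int_{\cC^+\setminus\cC}\bigl(\psi(\tilde\rho)-\tfrac12\tilde\rho\phi\bigr)-\eta\Sigma.
\end{equation}

\smallskip\emph{Step 4: filling the gaps.} Apply Lemma \ref{L:fill} with this $\phi$ and with $f=\tilde\rho\one_\cC$. If $p\in\cC$ is farther than $\sqrt d$ from every $V_i$, then $\EE|\Xi_0(p)-1|\le\eta$. Suppose instead that $p$ is within $\sqrt d$ of $V_i$. By \eqref{E:model} and \eqref{E:residual}, $\Xi_0(p)-1$ is then within $\eta$ in $L^1$ of $e^{m_S(p)}\Delta_S(p)$, computed for $X_i$ with $S=V_i\times[0,1]$. Also $f(p)$, $\phi(p)$ and $K_0f(p)$ are insensitive functions of $X_i$.

Only one index $i$ occurs in this way within the range of $K_0$ from a given point. So Corollary \ref{C:weak} verifies the hypothesis of Lemma \ref{L:fill}, and Lemma \ref{L:poisson} lets us replace $\Xi_0$ by $1$ in its conclusion. We get a packing $X''$ with
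\[
\cP(X'')\ge\cP(X')+\EE\int_\cC\bigl(\psi(\tilde\rho)-\tilde\rho\phi-\tfrac12\tilde\rho K_0f\bigr)-\eta\Sigma.
\]
Add \eqref{E:kept} and use $\int_\cC\tilde\rho\phi=\int_{\cC^+\setminus\cC}\tilde\rho K_0f$. Then apply Lemma \ref{L:entropy}(c) to each $U_i$. This gives
\[
\log Z\ge\int_{(\cC^+)^c}\pi_\iota+\EE\int_{\cC^+}(P_*-\tilde\en)-\eta\Sigma\ge\int\pi_\iota-\EE\int(\tilde\en-\en_\iota)-\eta\Sigma.
\]
Average over the shifts, and apply \eqref{E:share} and \eqref{E:join}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cost}]
Let $u=\EE\cE_{t_1}$. Let $D'$ consist of $D$ and all blocks on which $u$ has average at least $\theta/d$. For $b\in D$ we have $g_{t_2-t_1}*u(x_b)\ge\theta/3$. The blocks outside $D'$ contribute at most $C\theta/d+\eta$ to this, by the observation preceding \eqref{E:harnack}. Summing over $b\in D$ and using \eqref{E:sum}, we find $\int_{D'}u\ge c\theta|D|$. Hence $\int_{D'}u\ge\theta|D'|/(2d)$.

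Apply Lemma \ref{L:entropy}(c) to the translates of $D'$, and then Lemma \ref{L:coercive} and \eqref{E:pressure}:
\[
\int_{D'}\bar\pi\le\int_{D'}(P_*-\EE H_{t_1})+\eta|D'|\le(\mathsf p-c\theta/d)|D'|.
\]
Let $A_\sigma$ be the set of blocks outside $D'$ that are typically in phase $\sigma$. Different sets $A_\sigma$ do not touch, so $\sum_\sigma|\partial A_\sigma|\le2d|D'|/\ell$. By Lemma \ref{L:leaves},
\[
\cP(X)=\int\bar\pi\le\log Z-\Bigl(\frac cd-\frac{2d^2}Q\Bigr)\theta|D'|.
\]
The proposition follows from \eqref{E:variational}.
\end{proof}

\section{A Peierls bound}\label{S:peierls}

Conditioning on the phases of some blocks would destroy tameness. We therefore condition on noisy labels, drawn by the exponential mechanism of McSherry and Talwar \cite{MT}. Give each block the scores
\[
s_{b,0}=\min\bigl(1,\cE_{t_2}(x_b)/\theta\bigr),\qquad s_{b,\sigma}=\min\bigl(1,\,(3-\cE_{t_2}(x_b)/\theta)_+,\,2\chi_{\sigma,t_2}(x_b)\bigr)\quad(\sigma\ge1).
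\]
At least one score equals $1$. Put $\tau=4^d$ and sample $X$ from $\mu$. Given $X$, label the blocks independently, giving $b$ the label $\sigma\ge0$ with probability proportional to $e^{10\tau s_{b,\sigma}}$.

A label is \textbf{false} if its score is less than $1/2$. This has conditional probability at most $e^{-4\tau}$. A true label $0$ implies $\cE_{t_2}(x_b)\ge\theta/2$. A true label $\sigma\ge1$ implies that $b$ is in phase $\sigma$. Call a block \textbf{defective} if its label is $0$ or false.

\begin{proposition}\label{P:peierls}
The probability that all blocks of a set $D$ have label $0$ is at most $e^{-\tau\#D}$. Any two given blocks are in the same phase with probability at least $1-e^{-d}$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{L:tame}
Conditioned on the labels of any set of blocks, $X$ is tame.
\end{lemma}

\begin{proof}
Adding a point changes $w$ on a set of measure at most $1$. So it changes $\rho$, $\nabla\rho$, $\en^+$ and $F_\sigma(\rho)$ by at most $d^CQ$ in $L^1(dp)$. By \eqref{E:sum}, the scores change by at most $d^CQ/(\theta\mathsf b)$ in total. The log-likelihood of the labels changes by at most $20\tau$ times this. That is less than $e^{-d}$, because $\mathsf b\ge(d/5)^d$.
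\end{proof}

\begin{lemma}\label{L:connect}
Suppose that in a cube of $\Z^k$, $k\ge2$, each set $U$ of sites is entirely defective with probability at most $\eps^{\#U}$. Then any two given sites are joined by a path of non-defective sites with probability at least $1-Ck\eps$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Changing one coordinate at a time reduces the claim to two sites on an axis-parallel line in a planar square. If both are non-defective and they are not joined, a $*$-connected set of defective sites separates them \cite{Timar}. This set meets the segment between them, say at distance $j\ge1$ from the nearer end. It has at least $j$ sites, since otherwise one could walk around it inside the square. The failure probability is thus at most $2\eps+2\sum_{j\ge1}(C\eps)^j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:peierls}]
Consider an event $\alpha$ that prescribes the labels on a set $S$ of blocks. Let $D\subset S$ be the set prescribed to be $0$, and let $D^*$ be the set of blocks outside $D$ that touch $D$. Give $\alpha$ the weight
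\[
\PP(\alpha)\,e^{\tau\#D}\,(N_0+2)^{\#(S\cap D^*)}.
\]
The empty prescription has weight $1$. For the first claim it suffices to show that no weight is larger. Choose $\alpha$ of maximal weight, with $S$ as small as possible, and suppose that its weight exceeds $1$. Then $D\ne\emptyset$. Since $(N_0+2)^{3^d}\le e^\tau$, we have
\begin{equation}\label{E:likely}
\PP(\alpha)\ge e^{-2\tau\#D}.
\end{equation}
Maximality has three consequences.

\begin{enumerate}[(i)]
\item We have $S=D\cup D^*$. Prescribing the most likely label at a block of $D^*\setminus S$ would increase the weight. Dropping a block of $S\setminus(D\cup D^*)$ would not decrease it.
\item Dropping one block $b\in S$ multiplies $\PP(\alpha)$ by at most $e^{2\tau}$. So, given $\alpha$, the label of $b$ is false with probability at most $e^{-2\tau}$.
\item Given $\alpha$, a set $U$ disjoint from $S$ is labelled $0$ throughout with probability at most $e^{-\tau\#U}$. Since the labels are independent given $X$, it is entirely defective with probability at most $(2e^{-\tau})^{\#U}$.
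\end{enumerate}

Condition on $\alpha$. By (ii), $\EE\cE_{t_2}(x_b)\ge\theta/3$ on $D$, and each block of $D^*$ is typically in its prescribed phase. For $b\notin S$, take the largest cube of blocks centered at $b$ that avoids $S$. One of its blocks touches a block $b'\in S$, and $b'\in D^*$ by (i). By (ii), (iii) and Lemma \ref{L:connect}, $b$ is typically in the phase prescribed at $b'$.

Lemma \ref{L:tame} and Proposition \ref{P:cost} now apply to the conditioned packing, whose density with respect to $\mu$ is at most $1/\PP(\alpha)$. They give
\[
-\log\PP(\alpha)\ge\theta\mathsf b\,\#D/d^2>2\tau\#D,
\]
contradicting \eqref{E:likely}. This proves the first claim. The second follows from it as in (iii), by Lemma \ref{L:connect} applied to the cube of all blocks.
\end{proof}

\section{Proofs of the main theorems}\label{S:main}

\begin{proof}[Proof of Theorem \ref{T:general}]
Sample $X$ from $\mu$. By Proposition \ref{P:peierls} and Markov's inequality, with probability $1-o(1)$ all but a fraction $o(1)$ of the blocks are in a single phase $\sigma$. By \eqref{E:near}, $F_\sigma(\rho_x)$ then has average $1-o(1)$ over $\bX_N$. So the average of $\rho$ is below $a_--\eps_0/2$ if the phase is light, and above $a_++\eps_0/2$ if it is heavy.

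The GNZ equation gives $\EE(\#X-\int w)^2\le C|\bX_N|$. Also $\widehat J(0)\int(\rho-w)=\int R$, so $\EE|\int(\rho-w)|\le\eta|\bX_N|$. Fix a large $d$. For all large $N$ and all $\zeta\in[\zeta_-,\zeta_+]$, we conclude that
\[
\mu\bigl(\#X\le a_-|\bX_N|\bigr)+\mu\bigl(\#X\ge a_+|\bX_N|\bigr)\ge0.9.
\]
The first term is at least $0.9$ at $\zeta_-$, and the second is at least $0.9$ at $\zeta_+$. By continuity, both are at least $1/3$ at some $\zeta_N$. Hence, for all real $s$,
\[
Z(\zeta_Ne^s)\ge\tfrac13Z(\zeta_N)\exp\bigl(\max(a_-s,a_+s)\,|\bX_N|\bigr).
\]
The finite-volume pressures are convex in $\log\zeta$, so they converge locally uniformly. At any limit point $\zeta_c$ of $(\zeta_N)$, the pressure therefore has left derivative at most $a_-$ and right derivative at least $a_+$.

The last assertion is standard. At a point of differentiability, a subsequential local limit of the measures $\mu$ is a translation-invariant Gibbs measure whose intensity is the derivative. Take further limits as such points approach $\zeta_c$ from either side. The uniform Ruelle bound ensures that these limits exist, are Gibbs measures, and preserve intensities.
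\end{proof}

If $B$ is a ball for a flat metric, we may average these measures over the compact group of isometries fixing $0$. This makes them isometry-invariant and does not change their intensities.

\begin{proof}[Proof of Theorem \ref{T:cylinder}]
Put $\beta=d/(8r^2)$ and dilate $\R^d$ by $\sqrt{2\beta}$. The model becomes the $(d,d,\beta)$-model with $\bX=\bY$, $B=B_0$ and $\zeta=\lambda v_d(2r)$. Apply Theorem \ref{T:general}. The upper bound on the jump holds because the intensity is at most the activity.
\end{proof}

For Theorem \ref{T:embedded} we use the following form of Siegel's mean value theorem, due to Venkatesh \cite{Venkatesh} for $j=2$ and given for all $j\ge2$ in \cite{Gargava}.

\begin{fact}\label{F:siegel}
Let $q$ be an odd prime, $\omega$ a primitive $q$th root of unity, and $j\ge2$. There is a random $\Z[\omega]$-lattice $\Lambda\cong\Z[\omega]^j$ in $(\mathbb Q(\omega)\otimes\R)^j$, of any prescribed covolume $V$, such that
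\[
\EE\sum_{u\in\Lambda\setminus\{0\}}f(u)=V^{-1}\int f
\]
for every compactly supported Riemann integrable $f$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{T:embedded}]
Fix $\beta=\beta_*$ and a large $d>k$, and set $j=d-k+1$. After rescaling $z$, we have $\bY=\R^k\times\R^j/\Gamma_0$ with $\Gamma_0=(d\Z)^{d-k}\times\sqrt{2\beta}\,\Z$, and $B_0$ is the ball of radius $\sqrt d$.

Let $s>0$ be large and $q$ a large prime. Put $m=j(q-1)$ and $\varrho^2=m/(2s)$. Identify the space in Fact \ref{F:siegel} with $\R^m$ by the trace form, so that $\omega$ acts as an isometry. Scale $\Lambda$ so that $\Lambda'=(1-\omega)\Lambda$ has covolume $v_m(\varrho)$. As a fixed linear image of $\Lambda$, the lattice $\Lambda'$ also satisfies the mean value formula. Both $\Lambda/\Lambda'$ and $\Gamma_0/q\Gamma_0$ are isomorphic to $\mathbb F_q^j$. Identify them by a uniformly random isomorphism, and let
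\[
\Gamma=\{(u,u')\in\Gamma_0\times\Lambda:\ u+q\Gamma_0=u'+\Lambda'\},\qquad\bX=\R^k\times\R^{j+m}/\Gamma.
\]
The projection $\varpi:\bX\to\bY$ has fibers $\R^m/\Lambda'$. Let $B\subset\bX$ be the ball of radius $2r=\sqrt{\varrho^2+d}$. Over $y\in\R^{k+j}$, the Euclidean ball of this radius has a slice of volume $\kappa(y)v_m(\varrho)$, where
\[
s(d-|y|^2)\le\kappa(y)=\Bigl(1+\frac{d-|y|^2}{\varrho^2}\Bigr)_+^{m/2}\le e^{s(d-|y|^2)}.
\]

We first check \eqref{E:model}. The part of $B$ outside $\varpi^{-1}B_0$ contributes at most
\[
\int_{|y|^2\ge d}(1+|y|)e^{s(d-|y|^2)}\,dy,
\]
which tends to $0$ as $s\to\infty$. For $|y|^2<d$, count the $\Lambda'$-translates of the slice that cover a uniform point of the fiber. This count has mean $\kappa(y)$. By the mean value formula, applied to the autocorrelation of the slice, it also has variance $\kappa(y)$. So it vanishes with probability at most $1/(s(d-|y|^2))$. By dominated convergence, $\EE|\varpi^{-1}B_0\setminus B|\to0$ as $s\to\infty$, uniformly in $q$. Fix $s$ so that \eqref{E:model} holds with probability at least $1/2$ for every $q$.

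It remains to exclude non-zero $(u,u')\in\Gamma$ of length at most $2r$. If $u'=0$, then $u\in q\Gamma_0$, and so $|u|\ge q>2r$ for large $q$. To count those with $u'\ne0$, note that $u'$ ranges over $\Lambda'$ if $u\in q\Gamma_0$, and otherwise over a uniformly random non-zero coset of $\Lambda'$ in $\Lambda$. Their expected number is therefore at most
\[
2\sum_{u\in\Gamma_0}e^{s(d-|u|^2)},
\]
which does not depend on $q$. But $(u,u')\mapsto(u,\omega u')$ is an isometry of $\Gamma$, so these vectors come in orbits of size $q$. The probability that there is one tends to $0$ as $q\to\infty$.

For large $q$ we thus obtain a $(d,k,\beta_*)$-model in which every non-zero vector of $\Gamma$ is longer than $2r$. Apply Theorem \ref{T:general} and rescale to $r=1$.
\end{proof}

\section{Open questions}\label{S:open}

The shortest periods in Theorem \ref{T:embedded} are only guaranteed to exceed one diameter. A natural next step towards $\R^n$ is to lengthen them.

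\begin{question}
For every $A$, is there a flat manifold $\R^n/\Gamma$ of injectivity radius at least $A$ on which unit hard spheres have a phase transition?
\end{question}

Lemma \ref{L:leaves} uses that two states of one phase can be joined much more cheaply than two different phases. This holds for layers that differ by a translation. We do not expect it for crystals that differ by a rotation, and this is the main obstacle to using the method in $\R^n$.

The heavy minimizers of the limiting functional are non-constant on the circle. We have not shown that their layers line up over arbitrarily long distances.

\begin{question}
In Theorem \ref{T:cylinder}, is there a Gibbs measure at the critical activity that is not invariant under rotations of the circle?
\end{question}

\end{document}
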